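# Virtual specialness from finite actions of Coxeter groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof of Agol's theorem that a geometric action of a hyperbolic group on a CAT(0) cube complex is virtually special. The proof needs only the basic geometry of cube complexes. It uses no malnormal special quotient theorem, no quasiconvex hierarchy theorem, no combination theorem and no relative hyperbolicity. Two constructions of finite actions of right-angled Coxeter groups take their place.

## 1. Introduction

The purpose of this paper is to prove the following theorem of Agol directly.

**Theorem 1.1** ([2, Theorem 1.1]). *If a word-hyperbolic group $G$ acts properly and cocompactly on a CAT(0) cube complex $X$, then some subgroup $F$ of finite index acts freely on $X$ with $X/F$ special.*

**Remark.** The group may have torsion, and the action need not be faithful. Hyperbolicity enters only through Lemma 2.4.

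**Corollary 1.2.** *Every closed hyperbolic 3-manifold has a finite cover which is Haken and fibers over the circle.*

Agol's proof rests on two theorems of Wise [22], the malnormal special quotient theorem and the quasiconvex hierarchy theorem. These depend on the combination theorems of Haglund–Wise [14] and Hsu–Wise [16], and on either cubical small cancellation or relatively hyperbolic Dehn filling [4]. The simplest account known to me is Shepherd's [21], which keeps both of Wise's theorems and quotes the appendix of [2]. None of these results is used below.

We keep Agol's plan of first making the walls compact and then coloring them at random. The difference is that our colorings define local isometries to right-angled Coxeter groups. Finite covers induced from a single Coxeter group match automatically, so the gluing argument shrinks to one lemma about finite permutation actions (Section 3). It follows that a special quotient with compact walls yields an invariant coloring (Section 4). Conversely, compatible colorings of the walls yield such a quotient (Section 5). This needs two filling theorems, which are proved in the appendix. Section 6 alternates the two steps, working up from the smallest intersections of walls to $X$ itself.

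Several ideas are borrowed. Solving gluing equations with an invariant measure is from [2], and Lemma 3.1 is modeled on a theorem of Bowen for free groups [8]. Colorings and Lemma 2.2 are forms of specialness and canonical completion [13]. Walls are thickened in the spirit of [15], and blocks are a version of factor systems [5]. Filling from the deepest intersections upward comes from [3], and wideness is adapted from [12]. Lemma A.1 is a windmill argument [10] under projection axioms like those of [7]. Closing paths by bending is due to Dahmani–Hagen–Sisto [11] and Clay–Mangahas [9]. The induction on generators in Theorem 5.2 follows Otto's construction of finite groups without short coset cycles [18].

## 2. Definitions

We take for granted the basic theory of CAT(0) cube complexes ([20], [19], [13], [5, §2]). A complex $X$ is identified with its vertex set, with the edge-path metric. Convex sets are nonempty. An action is *geometric* if it is proper and cocompact.

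A vertex is *adjacent* to a wall $W$ if it is an endpoint of an edge dual to $W$. These vertices form the *carrier* of $W$. The carrier is convex and consists of two convex *sides*, each a copy of $W$. Two walls *touch* if their carriers meet, so equal walls and crossing walls touch. Two crossing walls adjacent to a vertex span a square there.

Write $\operatorname{lk}W$ for the set of walls crossing $W$, and $A^\perp=\bigcap_{W\in A}\operatorname{lk}W$. A *clique* $\sigma$ is a set of pairwise crossing walls. Their intersection $X_\sigma$ is a CAT(0) cube complex whose walls are the members of $\sigma^\perp$, crossing as they do in $X$. We put $X_\emptyset=X$. If $G$ acts geometrically on $X$, then the stabilizer $G_\sigma$ acts geometrically on $X_\sigma$.

Finitely many pairwise intersecting convex sets have a common point (Helly). For convex $Y$, let $\mathcal W(Y)$ be the set of walls crossing $Y$, and let $\pi_Y$ be the gate map. We use two standard facts about gates.

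**(G1)** A wall separates $x$ from $\pi_Yx$ exactly when it separates $x$ from $Y$. It separates $\pi_Yx$ from $\pi_Yx'$ exactly when it crosses $Y$ and separates $x$ from $x'$.

**(G2)** For convex $Y,Z$, the set $\pi_Y(Z)$ is convex, has wall set $\mathcal W(Y)\cap\mathcal W(Z)$, and equals $Y\cap Z$ if that is nonempty. The map $\pi_Z$ takes it isomorphically onto $\pi_Z(Y)$. The walls separating a point of $\pi_Y(Z)$ from its image are those separating $Y$ from $Z$, and they cross every wall of $\mathcal W(Y)\cap\mathcal W(Z)$.

For a finite simple graph $S$, let $C(S)$ be the right-angled Coxeter group in which adjacent generators commute. We also write $C(S)$ for its Davis complex. Subsets $T\subset S$ are regarded as induced subgraphs.

**Definition 2.1.** A *coloring* of $X$ is a map $c$ from its walls to a finite simple graph $S$ such that distinct touching walls have distinct colors, and cross exactly when their colors are adjacent. Two colorings *agree* on a set of walls if they define there the same relations "equal colors" and "adjacent colors". A coloring, or a family of colorings, is *$G$-invariant* if $G$ preserves it up to agreement.

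Reading colors along any edge path from $x$ to $y$ gives an element $c(x,y)\in C(S)$. For fixed $o$, the map $x\mapsto c(o,x)$ is a local isometry, so it embeds $X$ as a convex subset of $C(S)$. If $H$ acts freely on vertices and preserves each color, then $h\mapsto c(o,ho)$ embeds $H$ in $C(S)$, and the embedding of $X$ is equivariant.

**Lemma 2.2.** *Let $C(S)$ act on the right on a set, and let $\Phi$ be a subset such that $\varphi,\varphi ab\in\Phi$ implies $\varphi a\in\Phi$ for adjacent $a,b$. Let each generator move a point of $\Phi$ as before if the result lies in $\Phi$, and fix it otherwise. This defines an action of $C(S)$ on $\Phi$.*

*Proof.* For $\varphi\in\Phi$ and adjacent $a,b$, the set of $w\in\langle a,b\rangle$ with $\varphi w\in\Phi$ is $\{1\}$, $\{1,a\}$, $\{1,b\}$ or the whole group. In each case the modified generators commute at $\varphi$. ∎

In particular $C(S)$ acts on the right on a colored complex $X$. The generator $a$ moves $x$ along its edge of color $a$, if there is one. This action commutes with color-preserving automorphisms, and $x\cdot c(x,y)=y$. An orbit of $C(T)$ is called a *$T$-slice*. Slices are convex, being the intersections of $X$ with cosets.

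**Definition 2.3.** $X$ is *separated* if there is $D$ such that at most $D$ walls cross both of any two disjoint walls. This property passes to each $X_\sigma$.

**Lemma 2.4.** *In the setting of Theorem 1.1, $X$ embeds equivariantly in a separated CAT(0) cube complex $X'$ which has the same walls and on which $G$ acts geometrically. Distinct walls that touch in $X$ cross in $X'$.*

*Proof.* Choose an integer $\delta$ such that geodesic quadrilaterals in $X^{(1)}$ are $\delta$-thin. Call two walls *near* if their carriers are within $2\delta$. Order the half-spaces by inclusion, but delete all relations between distinct near walls. The result is still transitive. Let $X'$ be the dual cube complex [19, 20]. A vertex of $X'$ is a choice of one half-space for each wall, differing finitely from a vertex of $X$, such that disjoint chosen half-spaces have near walls. Then $X$ embeds isometrically in $X'$, and distinct walls cross in $X'$ exactly when they are near.

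Let $\omega\in X'$ and $r=2\delta+2$. The convex hulls in $X$ of the $r$-neighborhoods of the half-spaces of $\omega$ meet pairwise. All but finitely many contain a given $o\in X$. By Helly, the remaining ones have nonempty intersection, and the gate $x$ of $o$ in that intersection lies in every hull. Each hull lies within $r\dim X$ of its half-space. So $\omega$ differs from $x$ only on walls at bounded distance from $x$. Hence $X'$ is locally finite, $X$ is coarsely dense in it, and the action is geometric.

Suppose $U,W$ are not near, and let $p$ be the midpoint of a shortest path between their carriers. Every geodesic between these carriers passes within $\delta$ of $p$. If $V$ is near both walls, one such geodesic stays within $3\delta$ of the carrier of $V$. That carrier therefore comes within $4\delta$ of $p$, which bounds the number of such $V$. ∎

## 3. Gluing one generator at a time

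This section contains the only gluing argument that we need. The *star* of $a\in S$ consists of $a$ and its neighbors.

**Lemma 3.1.** *Let $C(S)$ act on the right on a space $\Omega$, preserving a finite nonzero measure. Suppose that for each $a\in S$ the set $\Omega_a$ of points moved by $a$ is measurable, and that $C(\operatorname{star}a)$ acts on $\Omega_a$ through a finite group. Let $\mathcal P$ be a finite measurable partition of $\Omega$.*

*Then there are a nonempty finite $C(S)$-set $\Phi$ and a map $f:\Phi\to\Omega$ such that $f(\varphi a)$ and $f(\varphi)a$ always lie in the same cell of $\mathcal P$, and $\varphi a=\varphi$ whenever $f(\varphi)\notin\Omega_a$.*

*Proof.* List the generators as $a_1,\dots,a_p$, and write $\Omega_j=\Omega_{a_j}$. Refine $\mathcal P$ so that each $\Omega_j$ is a union of cells. Starting with $\mathcal P_{p+1}=\mathcal P$, choose a finite refinement $\mathcal P_j$ of $\mathcal P_{j+1}$ whose restriction to $\Omega_j$ is invariant under $C(\operatorname{star}a_j)$.

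Consider nonnegative weights $w$ on the cells of $\mathcal P_1$, extended additively, such that $w(B)=w(Ba_j)$ for all $j$ and all cells $B\subset\Omega_j$ of $\mathcal P_j$. The measure is a nonzero solution of these integer linear equations. So there is a nonzero integral solution $w$.

For $j=0,\dots,p$ we construct a nonempty finite set $\Phi$, an action of $\langle a_1,\dots,a_j\rangle$ on it, and a map $f:\Phi\to\Omega$ such that:

1. the numbers $|f^{-1}(B)|$, for $B\in\mathcal P_1$, are proportional to $w(B)$;
2. $f(\varphi a_i)$ and $f(\varphi)a_i$ lie in the same cell of $\mathcal P_i$ for $i\le j$.

For $j=0$, take $w(B)$ points over each cell $B$.

Given stage $j-1$, let $Q$ be the image of the acting group in $\operatorname{Sym}(\Phi)$. Replace $\Phi$ by $\Phi\times Q$, with the diagonal action and with $f$ depending on the first coordinate. Conditions 1 and 2 persist, and now all points have the same stabilizer.

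Let $J$ be generated by the $a_i$ with $i<j$ that are adjacent to $a_j$. For a cell $B\subset\Omega_j$ of $\mathcal P_j$, put $\Phi_B=f^{-1}(B)$. Since $\mathcal P_i$ refines $\mathcal P_j$, condition 2 gives $\Phi_Bg=\Phi_{Bg}$ for $g\in J$. The cells $B$ and $Ba_j$ have the same stabilizer $J_B$. The $J_B$-sets $\Phi_B$ and $\Phi_{Ba_j}$ have the same size and the same point stabilizers, so they are isomorphic.

Choose an isomorphism for one $B$ in each $J$-orbit. Extend equivariantly, and by the identity outside $f^{-1}(\Omega_j)$. This gives a permutation $\alpha$ of $\Phi$ which commutes with $J$ and takes each $\Phi_B$ to $\Phi_{Ba_j}$. Stage $j$ is the set $\Phi\times\{0,1\}$, where $a_j$ exchanges $(\varphi,0)$ with $(\varphi\alpha,1)$ and the earlier generators act on the first coordinate.

At stage $p$, each set $f^{-1}(\Omega_a)$ is invariant under the star of $a$, by condition 2. We may therefore redefine each $a$ to be the identity outside $f^{-1}(\Omega_a)$ without breaking any relation. ∎

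## 4. Invariant colorings

We now pass from a special quotient with compact walls to an invariant coloring. No hyperbolicity is needed.

**Theorem 4.1.** *Let $G$ act geometrically on $X$, and let $K\lhd G$ act freely on vertices. Suppose that for each wall $W$ the group $K_W=K\cap G_W$ has finite index in $G_W$, and that $kU\in K_WU$ whenever $k\in K$ and both $U$ and $kU$ touch $W$.*

*Then $G$ is virtually torsion-free, and $X$ has a $G$-invariant coloring with the following property.*

$(*)$ *Walls $U,U'$ that cross a common wall have equal colors exactly when $U'\in KU$, and adjacent colors exactly when $U'$ crosses a member of $KU$.*

*Proof.* **A random coloring.** Taking $U=W$ shows that distinct touching walls lie in distinct $K$-orbits. Let $\Theta$ be the graph on the $K$-orbits of walls in which distinct orbits are joined if they have touching representatives. It has bounded degree. So does the graph $\Theta'$ joining vertices at distance at most $3$ in $\Theta$. Let $d$ bound the degree of $\Theta'$.

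Give the vertices of $\Theta$ and the elements of $G/K$ independent uniform labels in $[0,1]$. The expected number of paths of length $j$ in $\Theta'$ from a given vertex along which the labels decrease is at most $d^j/j!$. So almost surely the labels are distinct and there is no infinite decreasing path. Let $\Lambda$ be the set of such labelings. The group $G/K$ acts freely on $\Lambda$, preserving the measure.

Given $\lambda\in\Lambda$, define $b$ on $\Theta$ recursively: $b(v)$ is the least positive integer not used by a $\Theta'$-neighbor with a smaller label. Put
$$c_\lambda(W)=\big(b(KW),\ \{b(KU):U\in\operatorname{lk}W\}\big).$$
Let $S$ be the finite graph of all pairs $(i,I)$ that occur, with $(i,I)$ adjacent to $(j,J)$ if $i\in J$ and $j\in I$.

Suppose $KU$ and $KU'$ are within distance $2$ in $\Theta$. Since $b$ distinguishes vertices within distance $3$, the two equivalences in $(*)$ hold for $U,U'$. If moreover $U$ touches $U'$ and $kU$ crosses $U'$, then $kU\in K_{U'}U$, so $U$ crosses $U'$. Thus each $c_\lambda$ is a coloring satisfying $(*)$, and $c_{g\lambda}(gW)=c_\lambda(W)$.

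**A Coxeter action.** Let $C(S)$ act on $X\times\Lambda$, using $c_\lambda$ on $X\times\{\lambda\}$. This action preserves the product of counting measure with the measure on $\Lambda$. It commutes with the diagonal action of $G$, which is free. Choose a measurable fundamental domain $\Omega$ for $G$ lying over finitely many vertices, and write
$$\omega w=\gamma(\omega,w)(\omega*w),\qquad \gamma(\omega,w)\in G,\quad \omega*w\in\Omega.$$
Then $*$ is a measure-preserving action of $C(S)$ on $\Omega$, and $\gamma$ is a cocycle.

If $a$ moves $(x,\lambda)$, then $x$ is adjacent to a wall $W$ of color $a$, and the star of $a$ keeps $x$ in the carrier of $W$. The group $K_W$ fixes $\lambda$ and has boundedly many orbits on this carrier. So the finitely generated group $C(\operatorname{star}a)$ has orbits of bounded size in $\Omega_a$, and acts there through a finite group.

Partition $\Omega$ by recording, for $\omega=(x,\lambda)$:

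- the vertex $x$;
- the elements $\gamma(\omega,a)$ for $a\in S$;
- the values of $c_\lambda$ on all walls that touch a wall adjacent to $x$.

The walls in the last item lie in finitely many $K$-orbits, so the partition is finite. Let $f:\Phi\to\Omega$ be given by Lemma 3.1.

**Finitely many colorings.** On $G\times\Phi$ put $(g,\varphi)a=(g\gamma(f(\varphi),a),\varphi a)$. By the choice of partition,
$$\gamma(f(\varphi),a)\,\gamma(f(\varphi a),a')=\gamma(f(\varphi),aa')\qquad(a,a'\in S).$$
So this is an action of $C(S)$, and it commutes with the free left action of $G$.

For $\xi=(g,\varphi)$ write $gf(\varphi)=(x_\xi,\lambda_\xi)$ and $c_\xi=c_{\lambda_\xi}$. Lemma 3.1 gives the following.

- If $x_\xi$ has no edge of $c_\xi$-color $a$, then $\xi a=\xi$.
- Otherwise $x_{\xi a}$ is the other end of that edge, and $c_{\xi a}=c_\xi$ on all walls touching a wall adjacent to $x_{\xi a}$.

Thus $\xi\mapsto x_\xi$ makes each $C(S)$-orbit $O$ a connected covering of the graph $X^{(1)}$. Boundaries of squares lift to loops, since adjacent colors commute. Hence $O\to X$ is a bijection.

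Define $c_O(W)=c_\xi(W)$ for any $\xi\in O$ over the carrier of $W$. As $\xi$ moves over this connected carrier, the values of $c_\xi$ on the walls touching $W$ do not change. So $c_O$ is well defined, and on those walls it coincides with a single $c_\lambda$. Therefore $c_O$ is a coloring satisfying $(*)$.

The fibers of $G\times\Phi\to X$ are finite, so there are finitely many orbits $O$. The group $G$ permutes them, and $c_{gO}(gW)=c_O(W)$. The stabilizer of $O$ acts freely on vertices and preserves $c_O$. It therefore embeds in $C(S)$, which is virtually torsion-free. Finally, $W\mapsto(c_O(W))_O$ is the required coloring, where tuples are adjacent if all their coordinates are adjacent. ∎

## 5. Making the walls compact

We first state the two filling theorems proved in the appendix.

### 5.1. Blocks and bending

Let a group $G$ act on a CAT(0) cube complex $X$. A *block system of height $\eta$* is a $G$-invariant collection of sets $\mathcal W(Y)$ with $Y$ convex, called *blocks*. It must contain $\emptyset$, $\mathcal W(X)$, all singletons and all links, be closed under pairwise intersection, and have no chain of more than $\eta$ blocks. A *sheet* of a block $A$ is any convex $Y$ with $\mathcal W(Y)=A$. A sheet $V$ *carries* $A$ if $A\subset\mathcal W(V)$.

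A *route* is a sequence $x_0,V_1,x_1,\dots,V_\ell,x_\ell$ in which each *syllable* $V_i$ is a sheet containing $x_{i-1}$ and $x_i$. Let $A$ be an infinite block with sheet $Y$. Define $d_A(x,x')$ to be the least length of a route from $\pi_Yx$ to $\pi_Yx'$ whose syllables are proper subsets of $Y$. By (G2), this is independent of $Y$, and a sheet that does not carry $A$ has $d_A$-diameter at most $1$.

Fix two further pieces of data.

- For each infinite block $A$, a subgroup $N_A\le G$ preserving every sheet of $A$. We require $N_{gA}=gN_Ag^{-1}$, and $N_A\le N_B$ for $A\subset B$.
- A $G$-invariant collection of *bases* $(Z,H)$, where $Z$ is convex and $H\le G$ preserves $Z$. It must include every pair $(\{x\},1)$.

A *filling* is a $G$-invariant set $\mathcal F$ of infinite blocks which contains all infinite sub-blocks of its members. Its *kernel* is $K=\langle N_A:A\in\mathcal F\rangle\lhd G$. Let $\mathcal F^+$ be the set of infinite blocks all of whose proper infinite sub-blocks lie in $\mathcal F$.

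Suppose a syllable $V_i$ carries $A\in\mathcal F$, and let $r\in N_A$. Then $rV_i=V_i$, so applying $r$ to $x_i,V_{i+1},\dots,x_\ell$ gives another route. We call this *bending by $r$*. It does not change the image of the route in $X/K$.

- A route is *$m$-tame* if, after any sequence of bends and for each $A\in\mathcal F^+$, at most $m$ of the pairs $x_{i-1},x_i$ are separated by a wall of $A$. Any route with at most $m$ syllables is $m$-tame.
- $\mathcal F$ is *$m$-closing* if, for every base $(Z,H)$ and $g\in K$, every $m$-tame route from $Z$ to $gZ$ can be bent successively by elements $r_1,\dots,r_j$ with
$$r_j\cdots r_1g\in H_{\mathcal F}:=\langle H\cap N_A:A\in\mathcal F\rangle.$$
- A block $A\in\mathcal F^+\setminus\mathcal F$ is *$\ell$-wide* if, for every base $(Z,H)$, all $z,z'\in Z$ and all $n\in N_A$, the inequality $d_A(z,nz')\le\ell$ implies $n\in(H\cap N_A)K$.

For one-point bases, closing says that short polygons in $X/K$ lift to $X$, and wideness says that the next relators are long. The empty filling is $m$-closing for every $m$.

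**Theorem 5.1.** *There is $\kappa$, depending only on $\eta$, with the following property. Let $\mathcal A\subset\mathcal F^+\setminus\mathcal F$ be a $G$-orbit such that $A\not\subset B^\perp$ for all $A,B\in\mathcal A$. If $\mathcal F$ is $(m+\kappa)$-closing and the members of $\mathcal A$ are $(m+\kappa)$-wide, then $\mathcal F\cup\mathcal A$ is $m$-closing.*

**Theorem 5.2.** *Given positive integers $s,\nu,L$, one can assign to each graph $T$ with at most $s$ vertices a finite-index subgroup $N(T)\lhd C(T)$, compatibly with graph isomorphisms, so that the following hold.*

*(a) $N(T)\cap C(T')=N(T')$ for $T'\subset T$.*

*(b) $N(T)$ acts trivially on every $C(T)$-set with at most $\nu$ points.*

*(c) Let $H\le C(T)$ preserve a convex set $Z\subset C(T)$ and have at most $\nu$ orbits on it. Suppose $g\in H\cap N(T)$, and that for some $z\in Z$ the element $z^{-1}gz$ is a product of at most $L$ elements of $\bigcup_{T'\subsetneq T}C(T')$. Then $g$ is a product of elements $h\in H$, each satisfying $z_h^{-1}hz_h\in N(T_h)$ for some $z_h\in Z$ and $T_h\subsetneq T$.*

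### 5.2. The quotient

Let $G$ act geometrically on a separated complex $X$. Suppose we are given, $G$-invariantly, for each wall $W$:

- a coloring $c_W$ of the complex $W$ onto a graph $S_W$;
- a torsion-free subgroup $H_W$ of finite index in $G_W$, preserving the sides of $W$ and each color of $c_W$.

Assume that $c_U$ and $c_W$ agree on $\{U,W\}^\perp$ whenever $U$ and $W$ cross. With the groups of Theorem 5.2, put
$$N_W=\{h\in H_W: c_W(x,hx)\in N(S_W)\}.\tag{1}$$
This subgroup has finite index in $H_W$ and does not depend on $x\in W$.

**Theorem 5.3.** *If $s,\nu,L$ are large enough, there is $K\lhd G$, acting freely on vertices, such that $K\cap G_W=N_W$ for all $W$ and the following hold for $k\in K$.*

*(i) If $U$ and $kU$ touch $W$, then $kU\in N_WU$.*

*(ii) If $U,U'\in\operatorname{lk}W$ and $U'$ crosses $kU$, then $U'$ crosses a member of $N_WU$.*

*Proof.* Here a slice means a $c_W$-slice in a side of some wall $W$. For each $T\subset S_W$, the $T$-slices partition a side of $W$ and are permuted by $H_W$. So there are finitely many $G$-orbits of slices, and the stabilizer in $H_W$ of a slice has finitely many orbits on it. Enlarge the constant $D\ge1$ of Definition 2.3 so that every finite slice has at most $D$ walls. The wall set of an infinite slice will be called a *slice block*.

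**Claim.** *Let $V$ be a slice, and let $P$ be a convex subset of a side of $W$, with $\mathcal W(P)\subset\mathcal W(V)$ and $|\mathcal W(P)|>D$. Suppose $E\in\operatorname{lk}W$ is adjacent to some $p\in P$ and has the $c_W$-color of some $E'\in\mathcal W(P)$. Then $E$ crosses $V$.*

We begin with an observation about any colored complex. Let $E,E'$ have the same color, let $E$ be adjacent to $x$, and suppose all walls separating $x$ from $y$ cross $E'$. Then $E$ is adjacent to $y$. Indeed, the first wall along a geodesic from $x$ to $y$ touches $E$ and has an adjacent color. So it spans a square with $E$, and we continue inductively.

Let $V$ lie in a side of $U$. Since $X$ is separated, $U$ equals or crosses $W$. By (G2), all walls separating $p$ from $q=\pi_Vp$ cross $E'$. The gate $p'$ of $p$ in the carrier of $U$ lies between $p$ and $q$, and in the given side of $W$. By the observation in $W$, the wall $E$ is adjacent to $p'$. If $U\ne W$, then $U$ touches $E$ at $p'$ and crosses $E'$, so it crosses $E$. In either case $c_U(E)=c_U(E')$. By the observation in $U$, the wall $E$ is adjacent to $q$. Its color occurs in the slice $V$, so it crosses $V$. This proves the claim.

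**The block system.** Let $A$ be a slice block. Since $X$ is separated, $A^\perp$ is a nonempty clique, and in particular is finite. Let $Y$ be convex with $\mathcal W(Y)=A$, and let $W\in A^\perp$. A wall separating $Y$ from the carrier of $W$ would lie in $A^\perp$ by (G2), and would be disjoint from $W$. So there is no such wall, and (G2) places $Y$ in a side of $W$. By the claim with $P=Y$, it is a $c_W$-slice. The graph $T_A=c_W(A)$ and the coloring $c$ of $Y$ do not depend on $W\in A^\perp$, by our assumption on the colorings.

If $Y,V$ are slices and $P=\pi_Y(V)$ has more than $D$ walls, the claim shows that $P$ is a slice. If $A\subsetneq B$ are slice blocks, then a sheet of $A$ lies properly in a sheet of $B$, so $T_A\subsetneq T_B$. It follows that we obtain a block system by taking $\mathcal W(X)$, the slice blocks, and all sets $\mathcal W(Y)$ of size at most $D$. We use one-point bases only.

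**The groups.** For a slice block $A$, let $H_A$ be its stabilizer in $\bigcap_{W\in A^\perp}H_W$. Distinct sheets of $A$ are separated by a wall of $A^\perp$, so $H_A$ preserves each sheet $Y$. The stabilizer of $Y$ in $H_W$ permutes the finite set $A^\perp$, so it contains $H_A$ with finite index. Hence $H_A\backslash Y$ is finite. Take $\nu$ at least as large as all these quotients, and $s\ge\max|S_W|$. Put
$$N_A=\{h\in H_A:c(y,hy)\in N(T_A)\},$$
where $y$ is any point in a sheet of $A$. To the block $\mathcal W(X)$ assign the group $G$. We have:

$(\dagger)$ If $W\in A^\perp$, $h\in H_W$, the points $y,hy$ lie in a sheet $Y$ of $A$, and $c(y,hy)\in N(T_A)$, then $h\in N_A$.

Indeed $hy=y\cdot c(y,hy)$, and $N(T_A)$ acts trivially on $H_A\backslash Y$ by (b). So $hy\in H_Ay$. As $H_W$ acts freely, $h\in H_A$.

By $(\dagger)$ and (a), $A\subset B$ implies $N_A\le N_B$. If $W$ is infinite then $(\operatorname{lk}W)^\perp=\{W\}$, so $N_{\operatorname{lk}W}=N_W$. If $W$ is finite then $N_W=1$.

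**Filling.** Let $t$ be the number of orbits of slice blocks, put $\ell=6+t\kappa$, and take $L\ge D\ell$. We fill these orbits one at a time, in order of $|T_A|$. We check that each block $A$ is $\ell$-wide when its turn comes.

Let $n\in N_A$ and $d_A(y,ny)\le\ell$. We may assume that $y$ lies in a sheet $Y$ of $A$. A proper subsheet of $Y$ either misses a color or has at most $D$ walls. So $c(y,ny)$ is a product of at most $D\ell$ elements of groups $C(T')$ with $T'\subsetneq T_A$.

Embed $Y$ and $H_A$ in $C(T_A)$ and apply (c). It writes $n$ as a product of elements $h\in H_A$, each with $c(z,hz)\in N(T')$ for some $z\in Y$ and $T'\subsetneq T_A$. Such an $h$ preserves the $T'$-slice through $z$. If this slice is finite, then $h=1$. Otherwise it is a sheet of a slice block $B\subsetneq A$, and $h\in N_B$ by (a) and $(\dagger)$. So $n$ lies in the current kernel, as required.

By Theorem 5.1, the filling by all slice blocks is $6$-closing. Let $K$ be its kernel. A route of length zero cannot be bent, so $K$ acts freely on vertices.

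**Short cycles of walls.** Let $W_0,\dots,W_j=kW_0$ be walls, with $k\in K$ and $1\le j\le3$, such that consecutive walls touch. We claim that
$$k^{-1}\in N_{W_1}\cdots N_{W_j}.\tag{2}$$
Take $x$ adjacent to $W_0$ and $W_1$. Join $x$ to $kx$ through the carriers of $W_1,\dots,W_j$, using one side and one dual edge of each as syllables. A bend of this route is by some $r\in N_{W_i}$. It replaces $k$ by $rk$, and $W_{i+1},\dots,W_j$ by their $r$-images. If (2) holds after the bend, then multiplying on the right by $r$ shows that it held before. Some sequence of bends leads to $k=1$, so (2) follows.

The sequence $W,W$ gives $K\cap G_W=N_W$. The sequence $U,W,kU$ gives $U\in N_W(kU)$, which is (i). The sequence $U,W,U',kU$ gives $U=nn'kU$ with $n\in N_W$ and $n'\in N_{U'}$. Then $n^{-1}U=n'kU$ crosses $U'$, which is (ii). ∎

## 6. Induction over intersections of walls

**Proposition 6.1.** *Let $G$ act geometrically on a separated complex $X$, and let $j\ge0$. For every clique $\sigma$ of size $j$, the group $G_\sigma$ is virtually torsion-free. The complexes $X_\sigma$ with $|\sigma|=j$ have a $G$-invariant family of colorings $c_\sigma$ such that, for each clique $\tau$ of size $j+1$:*

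1. *the colorings $c_\sigma$ with $\sigma\subset\tau$ agree on $\tau^\perp$;*
2. *walls of $\tau^\perp$ with the same color lie in one $G_\tau$-orbit.*

*Proof.* We use downward induction on $j$. For $j>\dim X$ there is nothing to prove. Assume the statement for $j+1$, and discard unused colors.

For the cliques $\tau$ of size $j+1$, choose equivariantly torsion-free finite-index subgroups $H_\tau\lhd G_\tau$ which preserve each color of $c_\tau$ and each half-space of each wall in $\tau$.

If $|\sigma|=j$, the walls of $X_\sigma$ are the complexes $X_\tau$ with $\tau\supset\sigma$. By condition 1 for $j+1$, the data $c_\tau,H_\tau$ satisfy the assumptions of Section 5.2 for the action of $G_\sigma$ on $X_\sigma$. There are finitely many orbits of cliques, so one choice of $s,\nu,L$ and of the groups $N(T)$ serves for all $\sigma$. Formula (1) then defines a $G$-invariant family of subgroups $N_\tau$, and $N_\tau$ does not depend on $\sigma$.

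Apply Theorem 5.3 and then Theorem 4.1 to one $\sigma$ in each orbit, and transport the resulting colorings by $G$. Each $G_\sigma$ is virtually torsion-free. By $(*)$, (i) and (ii), two walls $U,U'\in\tau^\perp$ have the same $c_\sigma$-color exactly when $U'\in N_\tau U$. They have adjacent colors exactly when $U'$ crosses a member of $N_\tau U$. Neither condition involves $\sigma$, so conditions 1 and 2 hold. ∎

*Proof of Theorem 1.1.* Apply Proposition 6.1 with $j=0$ to the complex $X'$ of Lemma 2.4. We obtain a coloring of $X'$ by a graph $S$, and a torsion-free subgroup $F_0$ of finite index in $G$ preserving each color. Let $F$ be the kernel of $F_0\to C(S)\to(\mathbb Z/2)^S$. It acts freely on $X$. Let $g\in F$.

If $W$ and $gW$ touch in $X$, then they touch in $X'$ and have the same color, so they are equal. Hence no wall of $X/F$ crosses or osculates itself.

Suppose $g$ exchanges the sides of $W$. A path from $x$ to $gx$ in the carrier of $W$ then reads the color of $W$ an odd number of times, contrary to the definition of $F$. Hence walls of $X/F$ are two-sided.

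Finally, suppose that distinct walls $U,W$ touch in $X$ and that $gU$ crosses $W$ in $X$. In $X'$, both $U$ and $gU$ cross $W$, and they have the same color. By condition 2, $gU\in G_WU$, so $U$ crosses $W$ in $X$. Hence walls of $X/F$ do not inter-osculate, and $X/F$ is special. ∎

## 7. Conclusion

The applications follow as in [2]. By [13], a group as in Theorem 1.1 is linear and its quasiconvex subgroups are separable.

*Proof of Corollary 1.2.* The fundamental group of a closed hyperbolic 3-manifold acts geometrically on a CAT(0) cube complex [17, 6]. By Theorem 1.1 and [13], a finite-index subgroup embeds in a right-angled Coxeter group. A closed hyperbolic 3-manifold with this property virtually fibers [1]. An orientable fibered cover is Haken. ∎

## Appendix A. The filling theorems

### A.1. Windmills

**Lemma A.1.** *Let $\Gamma$ act on a connected graph $\Delta$ and on a set $\mathcal I$. Assign equivariantly to each $A\in\mathcal I$ a subgroup $R_A$ fixing $A$, and a symmetric function $\delta_A\ge0$ on pairs of vertices which satisfies the triangle inequality. Suppose that the $R_A$ generate $\Gamma$, and that for some $\theta>0$:*

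1. *$\delta_A(x,y)\le\theta$ if $x,y$ are equal or adjacent;*
2. *for $A\ne B$, the vertex set is a union $P\cup Q$ with $\operatorname{diam}_AP\le\theta$ and $\operatorname{diam}_BQ\le\theta$;*
3. *$\delta_A(x,rx)\ge10\theta$ for all $x$ and all $r\in R_A\setminus\{1\}$.*

*Fix a vertex $x$. Then there is a complexity function from $\Gamma$ to a well-ordered set such that each $g\ne1$ admits $A$ and $r\in R_A$ for which $rg$ has smaller complexity and $\delta_A(x,rgx)\le6\theta$.*

*Proof.* We build increasing sets $\mathcal I_i\subset\mathcal I$ and $M_i\subset\Delta$, invariant under $\Gamma_i=\langle R_A:A\in\mathcal I_i\rangle$, such that $\operatorname{diam}_AM_i\le5\theta$ for $A\notin\mathcal I_i$. Start with $\mathcal I_0=\emptyset$ and $M_0=\{x\}$.

Let $\mathcal B$ be the set of $B\notin\mathcal I_i$ with $\operatorname{diam}_BM_i>\theta$. Let $\Gamma_{i+1}$ be generated by $\Gamma_i$ and the $R_B$ with $B\in\mathcal B$. Put $\mathcal I_{i+1}=\Gamma_{i+1}(\mathcal I_i\cup\mathcal B)$, and let $M_{i+1}$ be the $1$-neighborhood of $\Gamma_{i+1}M_i$. We must verify the diameter bound.

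Since $\mathcal B$ is $\Gamma_i$-invariant, any $g\in\Gamma_{i+1}$ can be written as $r_1\cdots r_\ell h$ with $r_t\in R_{B_t}$, $B_t\in\mathcal B$ and $h\in\Gamma_i$. Take $\ell$ minimal. Put
$$g_t=r_1\cdots r_t,\qquad Y_t=g_tM_i,\qquad A_t=g_{t-1}B_t=g_tB_t.$$
Minimality gives $r_t\ne1$ and $A_t\ne A_{t+1}$. For $\delta_{A_t}$, both $Y_{t-1}$ and $Y_t$ have diameter in $(\theta,5\theta]$, and by condition 3 they are at least $5\theta$ apart. Call $Y_0\cup\dots\cup Y_{t-1}$ the *past* at $t$, and $Y_t\cup\dots\cup Y_\ell$ the *future* at $t$.

We show by downward induction that every point of the future at $t$ is within $\theta$ of $Y_t$ for $\delta_{A_t}$. This is clear for $t=\ell$. For $t<\ell$, apply condition 2 to $A_t,A_{t+1}$. The set $Y_t$ lies in neither $P$ nor $Q$, so it meets both. By induction, the future at $t+1$ is at least $4\theta$ from $Y_t$ for $\delta_{A_{t+1}}$. It therefore misses $Q$ and lies in $P$, which proves the assertion. The symmetric assertion holds for the past. So the past and future at $t$ are at least $3\theta$ apart for $\delta_{A_t}$.

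Let $A\notin\mathcal I_{i+1}$. Every $Y_t$ has $A$-diameter at most $\theta$. Apply condition 2 to $A_t,A$, obtaining $P_t,Q_t$. Then $Q_t$ meets both $Y_{t-1}$ and $Y_t$, and contains either the past or the future at $t$. Take the largest $t$ for which $Q_t$ contains the past, or $t=0$ if there is none. Using $Q_t$ if $t>0$ and $Q_{t+1}$ if $t<\ell$, we see that every point of $Y_0\cup Y_\ell$ is within $\theta$ of $Y_t$ for $\delta_A$. Hence $\operatorname{diam}_A(M_i\cup gM_i)\le3\theta$. By equivariance $\operatorname{diam}_A(\Gamma_{i+1}M_i)\le3\theta$, and so $\operatorname{diam}_AM_{i+1}\le5\theta$.

The $M_i$ exhaust $\Delta$, so condition 3 gives $\Gamma=\bigcup\Gamma_i$. Give the identity the least complexity, and give $g\in\Gamma_{i+1}\setminus\Gamma_i$ the complexity $(i,\ell)$, ordered lexicographically. Take $A=A_1$ and $r=r_1^{-1}$. Then $rg$ has smaller complexity. Also $gx$ is within $\theta$ of $Y_1$, which contains $r_1x$, so $\delta_A(x,rgx)=\delta_A(r_1x,gx)\le6\theta$. ∎

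### A.2. Proof of Theorem 5.1

Put $e=5\eta$, $\theta=8e+4$ and $\kappa=10\theta$. Until Step 5, bends and tameness refer to $\mathcal F$, whose kernel is $K$. Let $A\in\mathcal A$, and call each $kA$ with $k\in K$ a *copy* of $A$.

Tameness is preserved by bending, translation, reversal and passage to subroutes. Tameness constants add under concatenation. A bend moves each syllable by an element of $K$. If a $\mu$-tame route has no syllable carrying $A$, then its ends are at $d_A$-distance at most $\mu$.

**Step 1: connectors.** Let $B$ be any infinite block, $Y$ a sheet of $B$, and $U\in B^\perp$. The projections of $Y$ to the two sides of $U$ are sheets of $B$ separated only by $U$. So $N_B$ preserves both half-spaces of $U$.

The set $B^\perp$ is a block, by the bound on chains. For $y\in Y$, the points separated from $y$ only by walls of $B^\perp$ form a convex set. By (G2) it contains the gate of $y$ in every sheet of $B$. By the previous paragraph it is therefore a sheet of $B^\perp$. Thus any two points in sheets of $A$ are joined by a *connector*: a route with two syllables, a sheet of $A$ and a sheet of $A^\perp$.

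A bend at the first syllable of a connector is by an element of $K\cap N_A$. A bend at the second is by an element of some $N_B$ with $A\subset B^\perp$, and such an element preserves every half-space of every wall of $A$. Both kinds lie in the stabilizer $K_A$ of $A$ in $K$. Closing a connector from $y$ to $ky$ shows that every $k\in K_A$ is a product of elements of these two kinds. The second kind does not change gates in sheets of $A$, so
$$\bar d_A(x,x'):=\min_{k\in K_A}d_A(x,kx')=\min_{k\in K\cap N_A}d_A(x,kx').$$
This is an $N_A$-invariant pseudometric, and wideness holds with $\bar d_A$ in place of $d_A$.

**Step 2: approaches.** An *approach to $A$* is an $e$-tame route which ends in a sheet of $A$ and has no syllable carrying a copy of $A$. We claim:

*If $x$ lies in a sheet $V$ carrying a copy of $A$, then there is an approach from $x$ to a copy of $A$ whose syllables all lie in $V$.*

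If $\mathcal W(V)$ is a copy of $A$, use the trivial route. Otherwise consider routes from $x$ whose syllables are proper subsheets of $V$, and which end at a point of a proper subsheet carrying a copy of $A$. Such routes exist by (G2). Let $p$ be a shortest one. No syllable of $p$ carries a copy of $A$, since we could otherwise stop earlier. Bends preserve $V$, so every route obtained by bending $p$ is again a shortest one.

Let $B\in\mathcal F^+$. Then $\mathcal W(V)\not\subset B$, because $\mathcal W(V)$ properly contains a copy of $A\notin\mathcal F$. So the projection $V'$ to $V$ of a sheet of $B$ is a proper subsheet. If $U\in B$ separates $x_{i-1}$ from $x_i$, then the intersection of $V$ with a side of $U$ is a proper subsheet meeting both $V_i$ and $V'$. For two such indices $i<j$, we can therefore join $x_{i-1}$ to $x_j$ using five proper subsheets. Minimality gives $j-i\le4$. Hence $p$ is $5$-tame.

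Repeat the construction in the smaller sheet that $p$ reaches. The process ends after fewer than $\eta$ rounds, proving the claim.

Let $E_A(x)$ be the set of endpoints of approaches to $A$ that start in $Kx$. It is nonempty, by the claim with $V=X$. Define
$$\delta_A(x,x')=\sup\{\bar d_A(y,y'):y\in E_A(x),\ y'\in E_A(x')\}.$$
These functions are symmetric and $G$-equivariant, satisfy the triangle inequality, and depend only on the $K$-orbits of $A$, $x$ and $x'$.

**Step 3: lifting.** *Let $(Z,H)$ be a base and $x\in Z$. Let $q$ be a $\mu$-tame route from $x'$ to $Z$, with $\mu\le m+2e+2$. Let $y\in E_A(x)$ and $y'\in E_A(x')$. Then there is $u\in K$ such that $q$, after bends and translation by $K$, runs from a point $x''$ to $uZ$, with $\bar d_A(ux,y)\le e$ and $\bar d_A(x'',y')\le e$.*

Concatenate an approach from some $kx$ to $y$, a connector from $y$ to $y'$, a reversed approach from $y'$ to some $k'x'$, and $k'q$. This route is $(m+\kappa)$-tame and runs from $kZ$ to $k'Z$. Bend it until it ends in $kZ$.

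Follow each bend made before $y$ by the inverse translation of the whole route, so that $y$ and $A$ stay in place. The final route then runs from $ux$ to $uZ$ for some $u\in K$. By Step 1, the point $y'$ has moved only by $K_A$. The two approach portions are still $e$-tame and have no syllable carrying $A$. This gives both inequalities.

Taking $Z=\{x\}$, we obtain for $\mu\le m+2e+2$:

$(\ddagger)$ *If a $\mu$-tame route from $x'$ to $Kx$ has no syllable carrying a copy of $A$, then $\delta_A(x,x')\le\mu+2e$.*

**Step 4: the windmill hypotheses.** Let $K'$ be the kernel of $\mathcal F'=\mathcal F\cup\mathcal A$. We apply Lemma A.1 with $\Gamma=K'/K$, $\Delta=X^{(1)}/K$, $\mathcal I=\mathcal A/K$ and $R_A=N_AK/K$.

Condition 1 follows from $(\ddagger)$, and it shows that $\delta_A$ is finite. For condition 3, take $r\in N_A\setminus K$ and $y\in E_A(x)$. Wideness for the base $(\{y\},1)$ gives $\delta_A(x,rx)\ge\bar d_A(y,ry)>10\theta$.

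For condition 2, let $A,B\in\mathcal A$ lie in different $K$-orbits, and fix points $a,b$ in sheets of $A,B$ respectively. No member of $\mathcal A$ properly contains another, since chains are bounded. Together with the hypothesis on $\mathcal A$, this shows that a connector for a copy of one of $A,B$ carries no copy of the other. Given $x$, take an approach from $x$ to a copy of $B$.

- If none of its syllables carries a copy of $A$, extend it by a connector to $Kb$. By $(\ddagger)$, $\delta_A(x,b)\le3e+2$.
- Otherwise, stop at the start of a syllable $V$ carrying a copy of $A$. Continue by an approach inside $V$ to a copy of $A$, and then by a connector to $Ka$. As $V$ carries no copy of $B$, no syllable of this route does. By $(\ddagger)$, $\delta_B(x,a)\le4e+2$.

This proves condition 2.

**Step 5: closing.** Now let bends and tameness refer to $\mathcal F'$. Fix a base $(Z,H)$ and $z'\in Z$. Let $g\in K'$, and let $p$ be an $m$-tame route from some $z\in Z$ to $gz'$. It is also $m$-tame for $\mathcal F$. We find the required bends by induction on the complexity of $gK$ given by Lemma A.1 for the vertex $Kz'$.

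If $g\in K$, use the closing property of $\mathcal F$. Otherwise there are $A\in\mathcal A$ and $r\in N_A$ such that $rgK$ has smaller complexity and $\delta_A(z',rgz')\le6\theta$. If a syllable of $p$ carries a copy $kA$, bend there by $krk^{-1}$ and apply induction.

If there is no such syllable, $(\ddagger)$ gives $\delta_A(z,gz')\le m+2e$. Hence $\delta_A(z',rz)\le6\theta+m+2e$. Choose $y\in E_A(z)$ and $y'\in E_A(z')$. Step 3, with $q$ trivial, provides $u\in K$ and points $z_1,z_1'\in uZ$ within $\bar d_A$-distance $e$ of $y,y'$ respectively. Therefore
$$\bar d_A(z_1',rz_1)\le6\theta+m+4e\le m+\kappa.$$
By wideness, $r\in(uHu^{-1}\cap N_A)K$. Conjugating by $u\in K$, we find $h\in H_{\mathcal F'}$ with $hK=rK$.

The route $hp$ runs from $Z$ to $hgz'$. By induction it admits bends $r_1,\dots,r_j$ with $r_j\cdots r_1hg\in H_{\mathcal F'}$. Bending $p$ by the elements $h^{-1}r_ih$ turns $g$ into $h^{-1}r_j\cdots r_1hg\in H_{\mathcal F'}$. ∎

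### A.3. Proof of Theorem 5.2

We may assume $\nu\ge2^s$. Let $\kappa$ be the constant of Theorem 5.1 for height $s+1$. Put
$$m_0=2L+2,\qquad m_{j+1}=2(m_j+\kappa)+2,\qquad M=m_{2^s}.$$

**The subgroups.** Let $N(\emptyset)=1$. Suppose $N$ is defined for graphs with fewer than $j$ vertices, and put
$$q_j=s+1+2^s\max_{|T|<j}[C(T):N(T)],\qquad \nu_j=\nu\,q_j^{M+\nu}.$$
For $|T|=j$, consider all actions of $C(T)$ on at most $\nu_j$ points in which $N(T')$ acts trivially for every $T'\subsetneq T$. Let $N(T)$ be the intersection of their kernels. It is normal, has finite index, contains each $N(T')$, and is respected by isomorphisms. Induction on $|T|$ gives the following.

**Criterion.** *Let $C(T)$ act on a set. Suppose that, for every nonempty $T'\subset T$, each $C(T')$-orbit either has at most $\nu_{|T'|}$ points or is fixed pointwise by $N(T')$. Then $N(T)$ acts trivially.*

This proves (b). In particular $N(T)=1$ when $C(T)$ is finite.

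**Convex sets.** Fix a graph $S$ with at most $s$ vertices, and let $C(S)$ act on its Davis complex on the left. By (G2), for convex $Y,Z$ there is a single element $u$ with
$$\pi_Y(Z)=\pi_Z(Y)\,u.\tag{3}$$
It is spelled by the colors of the walls separating $Z$ from $Y$, and it commutes with the colors of $\mathcal W(Y)\cap\mathcal W(Z)$.

**Lemma A.2.** *If $Z$ is convex and $T_1\subset S$, then $Z_1=Z\,C(T_1)$ is convex. For a coset $P$ of $C(T')$ there is $T_1'\subset T'$ with $\pi_P(Z_1)=\pi_P(Z)\,C(T_1')$.*

*Proof.* By (G1), $Z_1$ is the intersection of the half-spaces containing $Z$ whose walls have colors outside $T_1$. So it is convex.

Let $T_1'$ consist of the colors in $T_1\cap T'$ that are adjacent to the colors of all walls separating $P$ from $Z_1$. For $z\in Z$ and $t\in C(T_1)$, the walls separating $\pi_Pz$ from $\pi_P(zt)$ have colors in $T_1'$, by (G1) and (G2). This gives one inclusion.

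Conversely, let $p\in\pi_P(Z_1)$ have gate $pu$ in $Z_1$, and let $a\in T_1'$. The edges $\{p,pa\}\subset P$ and $\{pu,pua\}\subset Z_1$ are dual to the same wall. By (G2) this wall crosses $\pi_P(Z_1)$, so $pa\in\pi_P(Z_1)$. ∎

Taking $Z$ to be a point shows that cosets project to cosets. The sides of a wall of color $a$ are cosets of the subgroup generated by the neighbors of $a$. So the sets $A=\mathcal W(gC(T))$ form a block system of height $s+1$. By (3), the sheets of $A$ are cosets $guC(T)$ with $u$ centralizing $C(T)$. Hence $N_A=gN(T)g^{-1}$ is well defined and meets the requirements of Section 5.1.

The blocks of a given *type* $T$ form one orbit. Walls of equal color never cross, so $A\not\subset B^\perp$ for infinite blocks $A,B$ of the same type. As bases we take all pairs $(Z,H)$ such that $H$ has at most $\nu$ orbits on $Z$. By (3), any projection $\pi_P(Z)$ then meets at most $\nu$ orbits of $H$.

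**Lemma A.3.** *Let $\mathcal F$ be a $(2\ell+2)$-closing filling, with $2\ell\le M$. Then every $A\in\mathcal F^+\setminus\mathcal F$ is $\ell$-wide.*

*Proof.* We may assume $A=\mathcal W(C(T))$. The kernel $K$ contains $N(T')$ for all $T'\subsetneq T$. Let $(Z,H)$ be a base, and suppose $d_A(z,nz')\le\ell$ with $z,z'\in Z$ and $n\in N(T)$. The pair $(\pi_{C(T)}Z,\,H\cap C(T))$ is again a base, so we may assume that $Z$ and $H$ lie in $C(T)$. Then $z'$ and $nz'$ lie in a convex $H$-invariant set
$$\tilde Z=Z\,C(T_1)\cdots C(T_\ell),\qquad T_i\subsetneq T.$$
Let $\Phi$ be its image in the right $C(S)$-set $HK\backslash C(S)$. Each $N(T_i)$ acts trivially on that set, so $|\Phi|\le\nu q_{|T|}^{\ell}\le\nu_{|T|}$.

Suppose $\varphi,\varphi w\in\Phi$, where either $w=ab$ for adjacent generators $a,b$, or $w\in C(T')$. We claim that there are $v,v'\in\tilde Z$ over $\varphi,\varphi w$ with $v'=vab$ or $v'\in vC(T')$, respectively.

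Choose any $v\in\tilde Z$ over $\varphi$. Then $vw\in k\tilde Z$ for some $k\in K$. Take a route from $Z$ to $v$ with syllables of types $T_1,\dots,T_\ell$. Continue to $vw$ by two edges or by one coset of $C(T')$, and then to $kZ$ with types $T_\ell,\dots,T_1$. Bend this route until it ends in $Z$. Bends preserve types and $K$-orbits of points, and they never occur at an edge. This proves the claim.

Since $\tilde Z$ is convex, the case $w=ab$ verifies the hypothesis of Lemma 2.2. We obtain an action of $C(T)$ on $\Phi$, to which we apply the Criterion.

Let $\emptyset\ne T'\subsetneq T$ and $\varphi\in\Phi$. If the original orbit $\varphi C(T')$ lies in $\Phi$, then the action on it is unmodified, and $N(T')\le K$ fixes it pointwise.

Otherwise let $\varphi'\in\Phi\cap\varphi C(T')$. Lift $\varphi,\varphi'$ to points of $\tilde Z$ in one coset $P$ of $C(T')$. By Lemma A.2,
$$P\cap\tilde Z=\pi_P(\tilde Z)=\pi_P(Z)\,C(T_1')\cdots C(T_\ell').$$
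Each $T_i'$ is a proper subset of $T'$, since $P\not\subset\tilde Z$. The image of the connected set $\pi_P(Z)$ has at most $\nu$ points. So $\varphi'$ is reached from $\varphi$ by at most $2\ell+\nu$ multiplications, each by a generator or by an element of some $C(T'')$ with $T''\subsetneq T'$. Each such step has at most $q_{|T'|}$ possible outcomes. Hence $\Phi\cap\varphi C(T')$, which contains the modified orbit of $\varphi$, has at most $\nu_{|T'|}$ points.

By the Criterion, $N(T)$ acts trivially on $\Phi$. A geodesic from $z'$ to $nz'$ stays in $\tilde Z$ and spells $z'^{-1}nz'\in N(T)$. So its ends have the same image in $\Phi$. That is, $n=hk$ with $h\in H$ and $k\in K\cap C(T)$. Closing the route from $1$ to $k$ with the single syllable $C(T)$ shows that $k\in N(T)$. Thus $h\in H\cap N(T)$, as required. ∎

**End of the proof.** We prove (a) and (c) with $T=S$. Both are trivial if $C(S)$ is finite, so assume it is infinite.

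Fill the infinite proper types one at a time, in order of size. If the current filling is $m_{j+1}$-closing, then the next type is $(m_j+\kappa)$-wide by Lemma A.3, and the next filling is $m_j$-closing by Theorem 5.1. The empty filling is $M$-closing and there are fewer than $2^s$ steps. So the filling $\mathcal F$ by all infinite proper blocks is $(2L+2)$-closing. Let $K$ be its kernel. By Lemma A.3, the block $\mathcal W(C(S))$ is $L$-wide.

For (a), let $g\in N(S)\cap C(T')$ with $T'\subsetneq S$. Wideness for the base $(\{1\},1)$ gives $g\in K$. Closing the route from $1$ to $g$ with the single syllable $C(T')$ gives $g\in N(T')$.

For (c), wideness for the base $(\{z\},1)$ gives $g\in K$. The trivial route at $z$ runs from $Z$ to $gZ=Z$ and cannot be bent, so $g\in H_{\mathcal F}$. Consider a generator $h\in H\cap N_A$ of this group, where $A$ has a sheet $P$ of type $T'\subsetneq S$. It preserves $\pi_Z(P)$. Choose $z_h\in\pi_Z(P)$, and let $z_hu\in P$ be its gate. By (3), $u$ commutes with $z_h^{-1}hz_h$. Therefore
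$$z_h^{-1}hz_h=(z_hu)^{-1}h(z_hu)\in N(T').\qquad∎$$
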